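\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\Aut}{Aut}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lettertheorem}{Theorem}
\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\newtheorem{lettercorollary}[lettertheorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem*{claim}{Claim}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\title[Ordering One-Relator Products]{Ordering One-Relator Products of Left-Orderable Groups}
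\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the one-relator product $A*B/\ncl{w}$ of left-orderable groups $A,B$ is left-orderable whenever $w$ is neither conjugate into a factor nor a proper power. This strengthens the theorem of Gonz\'alez, Mittal and Wood that it is torsion-free. We determine exactly which pairs of orders on $A$ and $B$ extend to the quotient, and we show that when the relator is a proper power every torsion-free subgroup is still left-orderable. The main step is to solve an arbitrary equation over a left-orderable group inside a larger left-orderable group.
\end{abstract}

\maketitle

\section{Introduction}

In their solution of the Wiegold problem, Chen and Lodha extended the Freiheitssatz to one-relator products of left-orderable groups \cite{CL}. A group is \emph{left-orderable} if it carries a total order that is invariant under left multiplication. They asked whether such a one-relator product is torsion-free when the relator is not a proper power, and Gonz\'alez, Mittal and Wood have shown that it is.

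\begin{theorem}[{\cite[Theorem B]{CL}, \cite[Theorem A and Corollary B]{GMW}}]\label{thm:known}
Let $A,B$ be left-orderable groups, and let $w\in A*B$ be neither conjugate into a factor nor a proper power. Then $A$ and $B$ embed in $G=A*B/\ncl{w}$, the relative presentation is aspherical, and $G$ is torsion-free.
\end{theorem}

This leaves open whether $G$ belongs to the same class as its factors. For the smaller class of locally indicable groups the corresponding statement goes back to Brodski\u{\i} \cite{Bro} and Howie \cite{How}. Their arguments rely on maps onto $\Z$, which a finitely generated left-orderable group need not have \cite{Ber}. For general left-orderable factors, the relator $w=ab$ gives an amalgam over a cyclic subgroup, and this is left-orderable by work of Bludov and Glass \cite{BG}. We treat every relator.

\begin{lettertheorem}[Theorem \ref{thm:order}]\label{thm:A}
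Let $A,B$ be left-orderable groups, and let $w\in A*B$ be neither conjugate into a factor nor a proper power. Then $A*B/\ncl{w}$ is left-orderable.
\end{lettertheorem}

Our proof does not use Theorem \ref{thm:known}, and it recovers all of that theorem (see Corollary \ref{cor:aspherical}). It also shows that the group algebra of $G$ over any field has no zero divisors and only trivial units, since this holds for all left-orderable groups.

If the letters of $w$ are all positive, or all negative, for given orders on $A$ and $B$, then these orders cannot extend to a group in which $w=1$. This turns out to be the only obstruction.

\begin{lettertheorem}[Theorem \ref{thm:pairs}]\label{thm:B}
Let $A,B$ be left-ordered groups, and suppose that $w=a_1b_1\cdots a_mb_m$ is not a proper power, where $m\geq1$, $a_i\in A\setminus\{1\}$ and $b_i\in B\setminus\{1\}$. The two orders have a common extension to a left order on $A*B/\ncl{w}$ if and only if the letters $a_1,b_1,\dots,a_m,b_m$ do not all have the same sign.
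\end{lettertheorem}

In particular, any left order on one factor extends. For relators that are proper powers, torsion is the only obstruction to ordering a subgroup.

\begin{lettertheorem}[Theorem \ref{thm:order}]\label{thm:C}
Let $A,B,w$ be as in Theorem \ref{thm:A} and let $k\geq1$. A subgroup of $A*B/\ncl{w^k}$ is left-orderable if and only if it is torsion-free. The element $w$ has order $k$, and every element of finite order is conjugate to a power of $w$.
\end{lettertheorem}

These results come from a theorem about equations. Levin conjectured that every equation over a torsion-free group has a solution in some overgroup \cite{Lev}. This is known for left-orderable groups \cite{CL}, and equations with non-zero exponent sum have recently been solved over arbitrary groups \cite{OAI}. Neither result provides an order on the overgroup.

\begin{lettertheorem}[Corollary \ref{cor:closed}]\label{thm:D}
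Every left-orderable group embeds in a left-orderable group $\overline C$ such that, for every $w\in\overline C*\langle t\rangle$ not conjugate into $\overline C$, the equation $w(t)=1$ has a solution in $\overline C$.
\end{lettertheorem}

Chen and Lodha observed that a connected sum of two $3$-manifolds with non-trivial left-orderable fundamental groups is not a surgery on a knot in $S^3$. Theorem \ref{thm:A} gives the following stronger statement.

\begin{lettercorollary}[Corollary \ref{cor:surgery}]\label{cor:E}
Let $M_1,M_2$ be closed, connected, oriented $3$-manifolds whose fundamental groups have non-trivial left-orderable quotients. If $M$ is obtained by Dehn surgery on a knot in $M_1\#M_2$, then $\pi_1(M)$ has a non-trivial left-orderable quotient. If $M$ is irreducible, then $\pi_1(M)$ is left-orderable.
\end{lettercorollary}

Let us describe the method. A relative stacking in the sense of \cite{CL}, modelled on the stackings of Louder and Wilton \cite{LW}, is an action on the line in which $w$ fixes one point. We need an action in which $w$ fixes every point. Starting from one closed trajectory of $w$, we move its initial point upwards and define the unknown $t$ at the top of the trajectory so that the trajectory stays closed, as in the method of steps for delay equations. When several points share the top, we must solve a shorter equation. This is possible by induction, but only after enlarging the ordered set. The new points spoil the part already solved, and we repair it by solving a staggered system, in the manner of Magnus \cite{Mag}. The back-and-forth enlargement of ordered sets is in the spirit of \cite{BG}, and closing a trajectory by the intermediate value theorem is an idea from \cite{CL}.

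Two further extensions are not obtained here. We do not know whether Theorem \ref{thm:known} holds for all torsion-free factors, which would imply Levin's conjecture. Nor do we know whether a free product of $r\geq3$ non-trivial left-orderable groups keeps a non-trivial left-orderable quotient after $r-1$ relations are added, which would answer the question on normal rank in \cite{CL}.

\begin{remark}
Left orders and right orders on a group have the same positive cones. As in \cite{CL,GMW}, we work from now on with right orders and right actions.
\end{remark}

\noindent\textit{Organisation of the paper.} Section \ref{sec:partial} introduces partial solutions of an equation and the basic ways of enlarging them. In Section \ref{sec:solve} we extend partial solutions to solutions and deduce Theorem \ref{thm:D}. Theorems \ref{thm:A}, \ref{thm:B} and \ref{thm:C} and Corollary \ref{cor:E} are proved in Section \ref{sec:order}.

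\section{Partial Solutions and Background}\label{sec:partial}

A \emph{chain} is a totally ordered set, and $\Aut(X)$ is the group of order-preserving bijections of a chain $X$. For a group $C$, a \emph{$C$-chain} is a chain on which $C$ acts by such bijections, not necessarily faithfully. An \emph{extension} of a $C$-chain $X$ is a $C$-chain containing $X$ as an invariant ordered subset. A \emph{cut} of a chain is an initial segment. It is \emph{proper} if it is neither empty nor the whole chain. Cuts are ordered by inclusion.

We use the following standard facts (see \cite{CR,DNR}).
\begin{enumerate}[(O1)]
\item The group $\Aut(X)$ is right-orderable for every chain $X$. A right-ordered group $C$ is itself a $C$-chain, on which $C$ acts freely.
\item Subgroups, extensions and free products of right-orderable groups are right-orderable.
\item A group is right-orderable if and only if, for all non-trivial elements $h_1,\dots,h_r$, there are signs such that the semigroup generated by $h_1^{\pm1},\dots,h_r^{\pm1}$, with those signs, omits $1$.
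\end{enumerate}
A failure of the condition in (O3) is witnessed by finitely many relations. Hence a direct limit of right-orderable groups is right-orderable, even if the maps in the system are not injective.

We will also use the compactness theorem of first-order logic. Suppose we seek an extension of $X$ with automorphisms that send prescribed points to prescribed points and satisfy prescribed relations. These requirements are first-order, in a language with a constant for each point of $X$ and a function symbol for each element of $C$, each automorphism and its inverse. So it suffices to meet finitely many of them at a time.

\begin{definition}
An \emph{equation of length $n\geq1$} over $C$ is a word
\[
w=t^{\eps_1}g_1t^{\eps_2}g_2\cdots t^{\eps_n}g_n,\qquad \eps_i=\pm1,\quad g_i\in C,
\]
such that $g_i\neq1$ whenever $\eps_{i+1}=-\eps_i$. Indices are read modulo $n$. A \emph{solution} on a $C$-chain $X$ is an element $t\in\Aut(X)$ for which $w$ acts trivially on $X$.
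\end{definition}

Every element of $C*\langle t\rangle$ that is not conjugate into $C$ is conjugate to an equation. The next observation is what makes induction on length possible.

\begin{lemma}\label{lem:relabel}
Replace the occurrences of $t$ in an equation of length $n$ by letters $t_j$, not all the same, and let $t_c$ be one of the letters used. The resulting word is conjugate to an equation in $t_c$ of length less than $n$, over the free product of $C$ with the free group on the other letters.
\end{lemma}

\begin{proof}
Consider the subword between two cyclically consecutive occurrences of $t_c$ with opposite exponents. Either it is a single coefficient $g_i\neq1$, or it is a reduced word involving another letter. In both cases it is non-trivial.
\end{proof}

For the rest of this section, fix a right-orderable group $C$ and an equation $w$ of length $n$ over $C$.

A \emph{partial map} on a chain $X$ is the graph $\tau\subseteq X\times X$ of an order-preserving bijection between two subsets of $X$. We identify automorphisms with their graphs. An element $e=(e^-,e^+)$ of $\tau$ is an \emph{edge}. The edges form a chain, since both coordinates order them in the same way. A \emph{cycle} of $\tau$ is a tuple of edges $f=(f_1,\dots,f_n)$ with
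\begin{equation}\label{eq:cycle}
f_i^{\eps_i}g_i=f_{i+1}^{-\eps_{i+1}}\qquad\text{for all } i,
\end{equation}
where a superscript $\pm1$ on an edge selects the coordinate $\pm$. Thus a cycle records a closed trajectory of $w$, in which the $i$th occurrence of $t$ carries the \emph{entry} $f_i^{-\eps_i}$ to the \emph{exit} $f_i^{\eps_i}$.

If $f,f'$ are cycles and $f_i<f'_i$ for one $i$, then \eqref{eq:cycle} gives this for all $i$. So the cycles also form a chain. We write $\min f$ and $\max f$ for the lowest and highest edge of $f$, and call $f$ \emph{constant} if these agree.

\begin{definition}
A partial map $\tau$ is \emph{closed} if, for every $i$, every edge of $\tau$ is the $i$th edge of a cycle. It is a \emph{band from $f$ to $f'$}, where $f\leq f'$ are cycles of $\tau$, if:
\begin{enumerate}[(B1)]
\item every edge $e$ of $\tau$ satisfies $\min f\leq e\leq\max f'$;
\item for every $i$, every edge $e$ with $f_i\leq e\leq f_i'$ is the $i$th edge of a cycle;
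\item there are cycles $f=h^0\leq h^1\leq\dots\leq h^r=f'$ with $\min h^{j+1}\leq\max h^j$ for $0\leq j<r$.
\end{enumerate}
A band from $f$ to $f$ is a \emph{window at $f$}. For a cycle $f$ of any partial map $\tau$, we write $W_f(\tau)$ for the window $\{e\in\tau\mid\min f\leq e\leq\max f\}$.
\end{definition}

Note that (B2) and (B3) are automatic for a window. An automorphism is closed exactly when it is a solution. Being closed, or being a band from $f$ to $f'$, is unaffected by extending the chain and is preserved by increasing unions. For example, if $w=tat^{-1}b^{-1}$, a window prescribes a conjugating map on part of one fundamental domain of $b$.

We now explain how to insert any partial map into a cut of another. For a $C$-chain $Y$, define an extension
\[
Y^\sharp=Y\sqcup\{(K,y)\mid K\text{ a cut of }Y,\ y\in Y\}
\]
by placing the copy $\{K\}\times Y$ of $Y$ above $K$ and below $Y\setminus K$, and setting $(K,y)g=(Kg,yg)$. Let $\tau$ be a partial map on $Y$ and let $c$ be a cut of $\tau$. For each sign $s$, consider the cuts
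\[
K_c^s=\{y\mid y\leq e^s\text{ for some }e\in c\},\qquad
\overline K{}_c^s=\{y\mid y<e^s\text{ for all }e\in\tau\setminus c\}
\]
of $Y$, and the strictly increasing map $\iota_c^s\colon Y\to Y^\sharp$ given by
\[
\iota_c^s(y)=
\begin{cases}
(K_c^s,y)&\text{if }y\in K_c^s,\\
y&\text{if }y\in\overline K{}_c^s\setminus K_c^s,\\
(\overline K{}_c^s,y)&\text{if }y\notin\overline K{}_c^s.
\end{cases}
\]
For $e\in Y\times Y$ put $e[c]=(\iota_c^-(e^-),\iota_c^+(e^+))$, and for a partial map $\sigma$ on $Y$ put $\sigma[c]=\{e[c]\mid e\in\sigma\}$. Say that a pair \emph{lies in the gap at $c$} if, in both coordinates, it is above every edge of $c$ and below every edge of $\tau\setminus c$.

Cuts of the chain of cycles give cuts of $\tau$ in the following two situations.
\begin{enumerate}[(a)]
\item The map $\tau$ is closed, $F$ is the chain of all its cycles, and $d$ is any cut of $F$.
\item The map $\tau$ is a band from $f$ to $f'$, $F$ is the chain of cycles $h$ with $f\leq h\leq f'$, and $d$ is a proper cut of $F$.
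\end{enumerate}
In either case, set
\begin{equation}\label{eq:cuts}
d_i=\{e\in\tau\mid e\leq h_i\text{ for some }h\in d\}.
\end{equation}
The map $d\mapsto d_i$ is strictly increasing. In case (a) its image consists of all cuts of $\tau$. In case (b) its image consists of the cuts that contain $f_i$ but not $f_i'$.

\begin{lemma}\label{lem:insert}
Let $\tau$ be a partial map on a $C$-chain $Y$.
\begin{enumerate}
\item If $\sigma_c$ is a partial map on $Y$ for each $c$ in some set of cuts of $\tau$, then $\tau\cup\bigcup_c\sigma_c[c]$ is a partial map on $Y^\sharp$, and the edges of $\sigma_c[c]$ lie in the gap at $c$.
\item If $e\in Y\times Y$ lies in the gap at $c$, then $e[c]=e$.
\item In situation (a) or (b), if $e_1,\dots,e_n\in Y\times Y$ satisfy \eqref{eq:cycle}, then so do $e_1[d_1],\dots,e_n[d_n]$.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $\iota_c^s$ lies above $K_c^s$ and below $Y\setminus\overline K{}_c^s$, and distinct cuts are separated by an edge of $\tau$. This gives (1), and (2) is immediate. For (3), the edges $h_i$ with $h\in d$ are cofinal in $d_i$, and those with $h\in F\setminus d$ are coinitial in $\tau\setminus d_i$. Applying \eqref{eq:cycle} to these cycles $h$ gives
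\[
K_{d_i}^{\eps_i}g_i=K_{d_{i+1}}^{-\eps_{i+1}},\qquad
\overline K{}_{d_i}^{\eps_i}g_i=\overline K{}_{d_{i+1}}^{-\eps_{i+1}}.
\]
Therefore $\iota_{d_i}^{\eps_i}(y)g_i=\iota_{d_{i+1}}^{-\eps_{i+1}}(yg_i)$ for every $y\in Y$.
\end{proof}

\begin{lemma}\label{lem:complete}
Given a family of partial maps on a $C$-chain $X$, there is an extension of $X$ on which each of them is contained in an automorphism.
\end{lemma}

\begin{proof}
Replace each member $\tau$ of the family by $\tau\cup\bigcup_c\mathrm{id}_X[c]$, where $c$ runs over all cuts of $\tau$. This is a partial map on $X^\sharp$ whose domain and range contain $X$. Repeat countably many times and take the union.
\end{proof}

The last lemma of this section produces a cycle through any given point.

\begin{lemma}\label{lem:close}
Let $X$ be a $C$-chain and let $x\in X$. Some extension of $X$ has an automorphism $t$ for which $xw=x$. If $xg_n<x<xg_1$, then we can also require that $xt=x$.
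\end{lemma}

\begin{proof}
We first construct a partial map that forces $xw>x$. Place copies $Z_1<\dots<Z_n$ of $C$ above $X$, giving $Z_i$ a right order in which $g_i\geq1$. Let $z_i$ be the identity element of $Z_i$. Let $e_i$ be the pair with exit $z_i$ and entry $z_{i-1}g_{i-1}$, except that the entry of $e_1$ is $x$. Then $e_i<e_{i+1}$ in both coordinates. Indeed, in each coordinate we compare points from different summands, except when $\eps_{i+1}=-\eps_i$ and we compare $z_i$ with $z_ig_i$. In that case $g_i\neq1$, so $z_i<z_ig_i$. Any automorphism containing the $e_i$ gives $xw=z_ng_n>x$. The mirror construction, with copies of $C$ below $X$, forces $xw<x$.

If $xg_n<x<xg_1$, then $n\geq2$, and the first construction still works with $x$ in place of $z_1$. Now $e_1=(x,x)$, so it forces both $xt=x$ and $xw>x$. Apply the same construction to the equation $t^{-\eps_1}w^{-1}t^{\eps_1}$, whose first coefficient $g_n^{-1}$ moves $x$ upwards. This forces $xt=x$ and $xw<x$.

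By Lemma \ref{lem:complete}, in both cases some extension $Y$ has automorphisms $t_0,t_1$ with
\[
x\,w(t_0)<x<x\,w(t_1),
\]
and in the second case both fix $x$. By compactness it is enough to treat a finitely generated subgroup of $C$ containing the $g_i$, and finitely many points of $X$ including $x$. These points lie in a countable subset $Y_0\subseteq Y$ invariant under that subgroup and under $t_0^{\pm1},t_1^{\pm1}$. The lexicographic product $Y_0\times\Q$, with the action on the first coordinate, is order-isomorphic to $\Q$. Completing it, we may assume that $Y_0\subseteq\R$ and that all our maps are increasing homeomorphisms of $\R$. So is $t_\lambda=(1-\lambda)t_0+\lambda t_1$ for $0\leq\lambda\leq1$, and $t_\lambda$ fixes $x$ if $t_0$ and $t_1$ do. Since $x\,w(t_\lambda)$ is continuous in $\lambda$, it equals $x$ for some $\lambda$.
\end{proof}

\section{Solving Equations over Right-Orderable Groups}\label{sec:solve}

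This section is devoted to the following extension theorem.

\begin{theorem}\label{thm:extend}
Let $w$ be an equation over a right-orderable group $C$, and let $X$ be a $C$-chain. Let $\tau$ be a partial map on $X$ that is either closed (possibly empty) or a window. Then some extension of $X$ has a solution of $w$ containing $\tau$.
\end{theorem}

We argue by induction on the length $n$ of $w$. Until the proof is complete, we assume the theorem for all equations of length less than $n$ over all right-orderable groups. For $n=1$ this assumption is empty. We begin with staggered systems.

\begin{lemma}\label{lem:staggered}
Let $D$ and $J$ be chains. Suppose that each $d\in D$ is assigned elements $d_1,\dots,d_n\in J$, not all equal, and that each map $d\mapsto d_i$ is strictly increasing. Put
\[
w_d=t_{d_1}^{\eps_1}g_1\cdots t_{d_n}^{\eps_n}g_n.
\]
Let $\sigma_j$, for $j\in J$, be partial maps on a $C$-chain $X$, and assume one of the following:
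\begin{enumerate}[(i)]
\item $\sigma_j$ is empty whenever $j=\max_id_i$ for some $d\in D$;
\item $\sigma_j$ is empty whenever $j=\min_id_i$ for some $d\in D$.
\end{enumerate}
Then some extension of $X$ has automorphisms $t_j\supseteq\sigma_j$ for which every $w_d$ acts trivially.
\end{lemma}

\begin{proof}
By compactness we may assume that $D$ is finite. We prove both cases together by induction on $|D|$. If $D$ is empty, use Lemma \ref{lem:complete}. Reversing the orders of $D$ and $J$ exchanges (i) and (ii), so for the inductive step we may assume (i).

Let $d$ be the largest element of $D$, and put $b=\min_id_i$, $c=\max_id_i$ and $D'=D\setminus\{d\}$. The letter $t_c$ occurs in no word indexed by $D'$. By induction, some extension $X_1$ of $X$ has automorphisms $t_j\supseteq\sigma_j$, for $j\neq c$, that solve the system $D'$.

We next make sure that the coefficients of $t_c$ in $w_d$ do not collapse. Let $E$ be the free product of $C$ with the free group on the letters $t_j$, $b\leq j<c$. Give $E$ a right order and regard it as a $C$-chain. Prescribe these $t_j$ on $E$ to be right multiplications, and prescribe nothing for the other letters. Every $d'\in D'$ has $\min_id'_i<b$, so case (ii) of the inductive hypothesis applies. It solves the system $D'$ on an extension $Z$ of $E$, and the group $E$ acts faithfully on $Z$.

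Let $X_2$ be the ordered sum of $X_1$ and $Z$, and let $C'=\Aut(X_2)$. We have a homomorphism $C\to C'$ and elements $t_j\in C'$, for $j\neq c$, that satisfy the relations indexed by $D'$. The induced map $E\to C'$ is injective. By Lemma \ref{lem:relabel}, the word $w_d$ is conjugate to an equation in $t_c$ of length less than $n$ over the right-orderable group $C'$. It therefore has a solution on a $C'$-chain extending $X_2$. The relations indexed by $D'$ hold in $C'$, so they hold on this chain too. Since $\sigma_c$ is empty, we are done.
\end{proof}

This lets us add arbitrary edges at either end of a band.

\begin{lemma}\label{lem:repair}
Let $\tau$ be a band from $f$ to $f'$ on $X$, and let $h$ be $f$ or $f'$. Let $\sigma$ be a window at $h$ on $X$ that contains $W_h(\tau)$. Then some extension of $X$ has a band from $f$ to $f'$ containing $\tau\cup\sigma$.
\end{lemma}

\begin{proof}
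Let $J$ be the chain of proper cuts of $\tau$. Let $D$ be the chain of proper cuts of the chain of cycles between $f$ and $f'$, and define $d_i\in J$ by \eqref{eq:cuts}.

Given $d\in D$, condition (B3) provides cycles $h^j\in d$ and $h^{j+1}\notin d$ with $\min h^{j+1}\leq\max h^j$. Choose $i$ and $l$ with $h^j_i=\max h^j$ and $h^{j+1}_l=\min h^{j+1}$. Then the edge $\min h^{j+1}$ belongs to $d_i$ but not to $d_l$. So $d_1,\dots,d_n$ are not all equal.

Each edge of $\sigma\setminus\tau$ lies in the gap at a unique $c\in J$. Let $\sigma_c$ be the set of those in the gap at $c$. Suppose $h=f$. If $\sigma_c$ is non-empty then $\max f\notin c$, whereas $\max f$ belongs to $\max_id_i$ for every $d\in D$. So condition (i) of Lemma \ref{lem:staggered} holds. If $h=f'$, condition (ii) holds in the same way.

We obtain automorphisms $t_c\supseteq\sigma_c$ of an extension $Y$ for which every $w_d$ acts trivially. Regard $\tau$ as a partial map on $Y$, and put
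\[
\tau'=\tau\cup\bigcup_{c\in J}t_c[c].
\]
By Lemma \ref{lem:insert}, this is a partial map on $Y^\sharp$ containing $\sigma$. It satisfies (B1) because the cuts in $J$ are proper, and it inherits (B3).

To check (B2), consider a new edge between $f_i$ and $f_i'$. It has the form $e_i[d_i]$ for some $d\in D$ and $e_i\in t_{d_i}$. Since $w_d$ acts trivially, following $w_d$ through $e_i$ gives edges $e_l\in t_{d_l}$, for $1\leq l\leq n$, that satisfy \eqref{eq:cycle}. By Lemma \ref{lem:insert}(3), the edges $e_l[d_l]$ form a cycle of $\tau'$.
\end{proof}

\begin{lemma}\label{lem:glue}
Let $\tau$ be a band from $f$ to $f'$ and let $\rho$ be a band from $f'$ to $f''$, both on $X$. If $W_{f'}(\tau)\subseteq W_{f'}(\rho)$, then some extension of $X$ has a band from $f$ to $f''$ containing $\tau\cup\rho$.
\end{lemma}

\begin{proof}
Put $\tau_0=\tau$ and $\rho_0=\rho$. Apply Lemma \ref{lem:repair} to the two bands alternately, extending the chain each time. We get bands $\tau_j$ from $f$ to $f'$ and $\rho_j$ from $f'$ to $f''$ with
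\[
\tau_{j+1}\supseteq\tau_j\cup W_{f'}(\rho_j),\qquad
\rho_{j+1}\supseteq\rho_j\cup W_{f'}(\tau_{j+1}).
\]
The unions $\tau_\infty$ and $\rho_\infty$ are bands with the same window at $f'$. The other edges of $\tau_\infty$ are below $\min f'$, and the other edges of $\rho_\infty$ are above $\max f'$. Hence $\tau_\infty\cup\rho_\infty$ is a partial map, and it satisfies (B1) and (B3) for $f$ and $f''$. An edge between $f_i$ and $f'_i$ belongs to $\tau_\infty$, and an edge between $f_i'$ and $f_i''$ belongs to $\rho_\infty$. This gives (B2).
\end{proof}

We can now lengthen a band.

\begin{lemma}\label{lem:step}
Let $\tau$ be a band from $f$ to $f'$ on $X$, and let $\mu$ be an edge of $f'$ other than $\min f'$. Then some extension of $X$ has a band containing $\tau$, from $f$ to a non-constant cycle $f''>f'$, such that $\mu$ is an edge of $f''$ and
\[
\{i\mid f'_i\geq\mu\}\subsetneq\{i\mid f''_i\geq\mu\}.
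\]
\end{lemma}

\begin{proof}
The set $S=\{i\mid f'_i\geq\mu\}$ is a non-empty proper subset of $\{1,\dots,n\}$. By Lemma \ref{lem:complete}, some extension $X_0$ has an automorphism $t_0\supseteq\tau$. Then $X_0$ is a chain for the right-orderable group $C_0=C*\langle t_0\rangle$.

Form $w_S$ from $w$ by replacing the $i$th occurrence of $t$ with $t_1$ if $i\in S$, and with $t_0$ otherwise. By Lemma \ref{lem:relabel}, this word is conjugate to an equation in $t_1$ of length less than $n$ over $C_0$. For this equation, $\{e\in\tau\mid e\geq\mu\}$ is a window at the cycle $(f'_i)_{i\in S}$. By induction, this window is contained in a solution $t_1$ on a $C_0$-chain $X_1$ extending $X_0$.

Both $t_0$ and $t_1$ contain $\mu$. So the edges of $t_0$ up to $\mu$, together with the edges of $t_1$ from $\mu$ onwards, form an automorphism $t$ of $X_1$. It contains $\tau$.

For $y\in X_1$, following $w_S$ from $y$ gives edges $e_1(y),\dots,e_n(y)$ satisfying \eqref{eq:cycle}. The map $y\mapsto e_i(y)$ is an order-isomorphism from $X_1$ onto $t_1$ if $i\in S$, and onto $t_0$ if $i\notin S$. If $y'$ is the entry of $f'_1$, then $e_i(y')=f'_i$ for all $i$. For each $i\notin S$ there is a unique $y_i$ with $e_i(y_i)=\mu$, and $y_i>y'$. Let $y''$ be the least of these points.

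For $y'\leq y\leq y''$ we have $e_i(y)\geq\mu$ if $i\in S$, and $e_i(y)\leq\mu$ if $i\notin S$. Hence these edges form a cycle of $t$. Let $f''$ be the cycle at $y''$. Then $f''_i>\mu$ for all $i\in S$, and $f''_i=\mu$ for some $i\notin S$. The set
\[
\rho=\{e\in t\mid\min f'\leq e\leq\max f''\}
\]
is a band from $f'$ to $f''$. Indeed, we have just checked (B2), and (B3) holds because $\min f''\leq\mu\leq\max f'$. Since $\rho$ contains $W_{f'}(\tau)$, Lemma \ref{lem:glue} finishes the proof.
\end{proof}

\begin{proposition}\label{prop:window}
Every window on $X$ is contained in a closed partial map on some extension of $X$.
\end{proposition}

\begin{proof}
A window at a constant cycle is a single edge, and is already closed. So consider a window at a non-constant cycle $f^0$.

Suppose a band ends at a non-constant cycle $f'$. Applying Lemma \ref{lem:step} at most $n-1$ times, always with the edge $\mu=\max f'$, we enlarge it to a band ending at a non-constant cycle $f''$ with $\min f''=\max f'$. By reversing the order of the chain, we can do the same at the lower end. Doing this alternately gives an increasing sequence of bands $\tau_r$ from $f^{-r}$ to $f^r$, with $\min f^{j+1}=\max f^j$ for all $j\in\Z$.

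Every edge $e$ of $\tau_r$ satisfies
\[
f_i^{-r-1}\leq\min f^{-r}\leq e\leq\max f^r\leq f_i^{r+1}
\]
for all $i$. By (B2) for $\tau_{r+1}$, it is the $i$th edge of a cycle. So $\bigcup_r\tau_r$ is closed.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:extend}]
By Proposition \ref{prop:window}, we may assume that $\tau$ is closed.

\begin{claim}
Let $\tau$ be a closed partial map on $X$, let $x\in X$, and let $s$ be a sign. Then some extension of $X$ has a closed partial map that contains $\tau$ and has an edge $e$ with $e^s=x$.
\end{claim}

\begin{proof}
We may assume that $\tau$ has no such edge. Put $c=\{e\in\tau\mid e^s<x\}$, so that $\iota_c^s$ fixes $x$. Let $F$ be the chain of cycles of $\tau$. Each map $d\mapsto d_i$ of \eqref{eq:cuts} is a bijection from the cuts of $F$ to the cuts of $\tau$. Let $D$ be the set of cuts $d$ of $F$ for which $d_1,\dots,d_n$ are not all equal. The $n$ bijections agree outside $D$, so they all send $D$ onto the same set $J$.

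\textbf{Case 1:} $c\in J$. Apply Lemma \ref{lem:staggered} with all $\sigma_j$ empty. This gives automorphisms $t_j$ of an extension $Y$ for which every $w_d$ with $d\in D$ acts trivially. By Lemma \ref{lem:insert}, the partial map $\tau\cup\bigcup_{j\in J}t_j[j]$ on $Y^\sharp$ is closed. The required edge lies in $t_c[c]$.

\textbf{Case 2:} $c\notin J$. Then there is a cut $d$ of $F$ with $d_1=\dots=d_n=c$. By Lemma \ref{lem:close}, some automorphism of an extension has a cycle $f$ with $f_1^s=x$. Indeed, if $s=-\eps_1$ we apply that lemma to $w$ and $x$. If $s=\eps_1$, we apply it to the cyclic permutation of $w$ beginning with $t^{\eps_2}$ and the point $xg_1$. The edges of $f$ form a window. By Proposition \ref{prop:window}, they lie in a closed partial map $\sigma$ on an extension $Y$. By Lemma \ref{lem:insert}, the partial map $\tau\cup\sigma[c]$ on $Y^\sharp$ is closed, and $f_1[c]$ is the required edge.
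\end{proof}

Well-order the pairs $(x,s)$ and apply the claim to each in turn, taking unions at limit stages. We get a closed partial map on an extension whose domain and range contain $X$. Repeat this countably many times. The union is a closed automorphism containing $\tau$, that is, a solution. This completes the induction.
\end{proof}

\begin{corollary}\label{cor:closed}
Every right-orderable group $C$ embeds in a right-orderable group $\overline C$ that contains a solution of every equation over $\overline C$.
\end{corollary}

\begin{proof}
Given one equation, apply Theorem \ref{thm:extend} with $X=C$ and $\tau$ empty. If $Y$ is the resulting extension, then $\Aut(Y)$ is a right-orderable group containing $C$ and a solution. By transfinite iteration, $C$ embeds in a right-orderable group that solves all equations over $C$. Repeat countably many times and take the union.
\end{proof}

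\section{Orderability for One-Relator Products of Right-Orderable Groups}\label{section:main}\label{sec:order}

Throughout this section, $A$ and $B$ are right-orderable groups, $P=A*B$, and
\[
w=a_1b_1\cdots a_mb_m,\qquad a_i\in A\setminus\{1\},\quad b_i\in B\setminus\{1\},\quad m\geq1,
\]
is not a proper power. Up to conjugacy, this is the setting of Theorem \ref{thm:A}. Put $G=P/\ncl{w}$, and let $u_i$ be the prefix of $w$ with $i$ letters, for $0\leq i<2m$. Over any group $C$ containing $A$ and $B$, we have the equation
\[
\widehat w=ta_1t^{-1}b_1\cdots ta_mt^{-1}b_m.
\]
An automorphism $t$ of a $C$-chain defines a \emph{twisted action} of $P$, in which $a\in A$ acts as $tat^{-1}$ and $b\in B$ acts as $b$. In this action $w$ acts as $\widehat w$. So if $t$ is a solution, the twisted action factors through $G$.

A subgroup is \emph{relatively convex} if it is the stabiliser of a point for some action of the ambient group on a chain (see \cite{ADS}). The next lemma is a form of Chen and Lodha's theorem on the existence of relative stackings \cite[Theorem F]{CL}. We include a short proof, which needs no countability assumption.

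\begin{lemma}\label{lem:convex}
The subgroup $\langle w\rangle$ is relatively convex in $P$.
\end{lemma}

\begin{proof}
We recall two standard facts. First, an intersection of relatively convex subgroups is relatively convex: well-order the family and order the product of the corresponding chains lexicographically. Second, if $H'$ is relatively convex in $H$ and $H$ is relatively convex in $P$, then $H'$ is relatively convex in $P$. To see this, order the cosets of $H'$ first by their images in $H\backslash P$, and compare $H'hp$ with $H'h'p$, for $h,h'\in H$, as $H'h$ compares with $H'h'$.

Let $H$ be the intersection of all relatively convex subgroups of $P$ containing $w$. By these facts, $H$ is relatively convex, and no proper relatively convex subgroup of $H$ contains $w$.

Suppose that $H=H_1*H_2$ with both factors non-trivial. If $w$ is conjugate into one factor, then the kernel of the projection onto the other is a proper relatively convex subgroup containing $w$, which is impossible. Otherwise, after conjugating the splitting, $w$ is an alternating word beginning in $H_1$ and ending in $H_2$. Form the equation $\widehat w$ for this splitting, and apply Lemma \ref{lem:close} with $C=X=H$ and $x=1$. In the resulting twisted action of $H$, the stabiliser of $x$ contains $w$ and meets $H_2$ trivially. This is again impossible.

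So $H$ is freely indecomposable. It is not conjugate into $A$ or $B$, so it is infinite cyclic by the Kurosh subgroup theorem. As $w$ is not a proper power, $H=\langle w\rangle$.
\end{proof}

\begin{proposition}\label{prop:quotient}
The group $G$ has a right-orderable quotient $Q$ in which $A$ and $B$ embed and in which $u_0,\dots,u_{2m-1}$ are distinct.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:convex}, the set $X=\langle w\rangle\backslash P$ is a $P$-chain. Both $A$ and $B$ act faithfully on it. The points $x_i=\langle w\rangle u_i$ are distinct, by the normal form theorem for free products. The edges $(x_i,x_i)$ form a cycle for $\widehat w$ over $C=P$, and hence a window. By Theorem \ref{thm:extend}, some extension $Y$ has a solution $t$ fixing every $x_i$. The twisted action of $G$ on $Y$ is faithful on $A$ and on $B$, and in it $u_i$ sends $x_0$ to $x_i$. Let $Q$ be the image of $G$ in $\Aut(Y)$.
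\end{proof}

It remains to order the kernel of the map to $Q$. We do this for all powers of $w$ at once.

\begin{theorem}\label{thm:order}
Let $k\geq1$ and $G_k=P/\ncl{w^k}$. Then $A$ and $B$ embed in $G_k$, the element $w$ has order $k$, and every element of finite order is conjugate to a power of $w$. A subgroup of $G_k$ is right-orderable if and only if it is torsion-free. In particular, $G=G_1$ is right-orderable.
\end{theorem}

\begin{proof}
Let $Q$ be any group as in Proposition \ref{prop:quotient}, with a fixed right order. Since $G_k$ maps onto $Q$, the factors embed in $G_k$. Let $N$ be the kernel of $P\to Q$ and let $R=N/\ncl{w^k}$ be the kernel of $G_k\to Q$.

The group $N$ acts freely on the Bass--Serre tree of $P$. The quotient graph $\Gamma$ has fundamental group $N$, and it has an edge joining $qA$ to $qB$ for each $q\in Q$. For each $q\in Q$, the edges $qu_0,\dots,qu_{2m-1}$ are distinct and form a loop $\gamma_q$. Up to conjugacy in $N$, these loops represent all the conjugates of $w$ in $P$. Attach a $2$-cell to $\Gamma$ along $\gamma_q^k$ for each $q$. The resulting complex $\Delta$ has fundamental group $R$.

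The highest edge of $\gamma_q$ is $\max_iqu_i$. Since the order is right-invariant, this is a strictly increasing function of $q$. Let $\Delta'$ be a finite connected subcomplex of $\Delta$, with $2$-cells indexed by $q_1<\dots<q_r$, and let $e_j$ be the highest edge of $\gamma_{q_j}$. Then
\begin{equation}\label{eq:triangular}
\text{$\gamma_{q_j}$ crosses $e_j$ exactly once and does not cross $e_l$ for $l>j$.}
\end{equation}
Deleting $e_r,\dots,e_1$ in turn leaves the $1$-skeleton of $\Delta'$ connected, so it has a spanning tree avoiding these edges. In the associated free basis, \eqref{eq:triangular} allows us to replace the generators $e_1,\dots,e_r$ by based loops representing $\gamma_{q_1},\dots,\gamma_{q_r}$. Therefore $\pi_1(\Delta')$ is the free product of a free group and $r$ cyclic groups of order $k$, generated by these loops.

The group $R$ is the direct limit of the groups $\pi_1(\Delta')$, over the finite connected subcomplexes containing a base vertex. Each $\gamma_q$ has order exactly $k$ at every stage that contains its $2$-cell, and hence in $R$. So $w$ has order $k$, and no non-trivial element of finite order in any $\pi_1(\Delta')$ dies in $R$. An element of finite order in $G_k$ lies in $R$, because $Q$ is torsion-free. It comes from an element of finite order in some $\pi_1(\Delta')$, so it is conjugate to a power of $w$.

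Now let $H\leq G_k$ be torsion-free. By the previous paragraph, the preimage of $H\cap R$ in each $\pi_1(\Delta')$ is torsion-free, and so it is free by the Kurosh subgroup theorem. Thus $H\cap R$ is a direct limit of free groups, and it is right-orderable by (O3). Since $H/(H\cap R)$ embeds in $Q$, the group $H$ is right-orderable by (O2). The converse is clear. Finally, $G_1$ is torsion-free because $w$ is trivial in it.
\end{proof}

The same complex recovers the asphericity theorem of \cite{GMW}. Let $L$ be obtained by joining a $K(A,1)$ to a $K(B,1)$ with an edge and attaching a $2$-cell along $w$.

\begin{corollary}\label{cor:aspherical}
The complex $L$ is aspherical.
\end{corollary}

\begin{proof}
We now know that we may take $Q=G$ in the proof above. For $k=1$, the complex $\Delta$ is then simply connected. By \eqref{eq:triangular}, each of its finite connected subcomplexes collapses to a graph, so $\Delta$ is contractible. Since $A$ and $B$ embed in $G$, the components of the preimages of $K(A,1)$ and $K(B,1)$ in the universal cover of $L$ are contractible. Collapsing each of them to a point is a homotopy equivalence onto $\Delta$.
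\end{proof}

Next we decide which orders on the factors extend.

\begin{theorem}\label{thm:pairs}
Fix right orders on $A$ and $B$. They have a common extension to a right order on $G$ if and only if the letters of $w$ do not all have the same sign.
\end{theorem}

\begin{proof}
A product of elements of the same sign is non-trivial, so the condition is necessary. Conversely, if it holds, then in the cyclic word $w$ some negative letter is followed by a positive one. After permuting $w$ cyclically, and exchanging $A$ and $B$ if necessary, we may assume that $b_m<1<a_1$.

Give $C=A\times B$ the lexicographic right order, and let $X=C$ and $x=1$. Then $xb_m<x<xa_1$. By Lemma \ref{lem:close}, some automorphism of an extension has a cycle for $\widehat w$ whose first edge is $(x,x)$. The edges of this cycle form a window. By Theorem \ref{thm:extend}, some extension therefore has a solution $t$ with $xt=x$.

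Consider the twisted action of $G$. A letter $b\in B$ sends $x$ to $xb$, and a letter $a\in A$ sends $x$ to $(xa)t^{-1}$. So an element of $A$ or $B$ moves $x$ upwards exactly when it is positive. Order $G$ by comparing the images of $x$, and break ties with any right order on $G$, which exists by Theorem \ref{thm:order}. This is a right order extending the two given ones.
\end{proof}

We finish with the application to Dehn surgery. We use the theorem of Boyer, Rolfsen and Wiest \cite[Theorem 1.1]{BRW} that the fundamental group of a compact, connected, orientable, irreducible $3$-manifold is left-orderable if it has a non-trivial left-orderable quotient.

\begin{corollary}\label{cor:surgery}
Let $M_1,M_2$ be closed, connected, oriented $3$-manifolds whose fundamental groups have non-trivial right-orderable quotients. Let $M$ be obtained by Dehn surgery on a knot in $M_1\#M_2$. Then $\pi_1(M)$ has a non-trivial right-orderable quotient, and it is right-orderable if $M$ is irreducible.
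\end{corollary}

\begin{proof}
Let $A$ and $B$ be the given quotients. Killing the whole peripheral subgroup of the knot exterior shows that $\pi_1(M)$ maps onto the quotient of $\pi_1(M_1)*\pi_1(M_2)$ by the class of the knot. Hence it maps onto $A*B/\ncl{v}$ for some $v\in A*B$. If $v$ is conjugate into one factor, this group maps onto the other factor. Otherwise $v$ is conjugate to a power of a word $w$ as above, and $\pi_1(M)$ maps onto $G$, which is non-trivial and right-orderable by Theorem \ref{thm:order}. The last assertion follows from the theorem of Boyer, Rolfsen and Wiest.
\end{proof}

\begin{thebibliography}{GMW26}

\bibitem[ADS18]{ADS}
Y.~Antol\'{\i}n, W.~Dicks and Z.~\v{S}uni\'c, \emph{Left relatively convex subgroups}, in: Topological Methods in Group Theory, London Math. Soc. Lecture Note Ser. 451, Cambridge Univ. Press, 2018.

\bibitem[Ber91]{Ber}
G.~M. Bergman, \emph{Right orderable groups that are not locally indicable}, Pacific J. Math. \textbf{147} (1991), 243--248.

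\bibitem[BG09]{BG}
V.~V. Bludov and A.~M.~W. Glass, \emph{Word problems, embeddings, and free products of right-ordered groups with amalgamated subgroup}, Proc. Lond. Math. Soc. (3) \textbf{99} (2009), 585--608.

\bibitem[BRW05]{BRW}
S.~Boyer, D.~Rolfsen and B.~Wiest, \emph{Orderable $3$-manifold groups}, Ann. Inst. Fourier \textbf{55} (2005), 243--288.

\bibitem[Bro84]{Bro}
S.~D. Brodski\u{\i}, \emph{Equations over groups, and groups with one defining relation}, Siberian Math. J. \textbf{25} (1984), 235--251.

\bibitem[CL25]{CL}
L.~Chen and Y.~Lodha, \emph{The Wiegold problem and free products of left-orderable groups}, arXiv:2510.26073, 2025.

\bibitem[CR16]{CR}
A.~Clay and D.~Rolfsen, \emph{Ordered Groups and Topology}, Graduate Studies in Mathematics 176, Amer. Math. Soc., 2016.

\bibitem[DNR14]{DNR}
B.~Deroin, A.~Navas and C.~Rivas, \emph{Groups, orders, and dynamics}, arXiv:1408.5805, 2014.

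\bibitem[GMW26]{GMW}
A.~Gonz\'alez, T.~Mittal and A.~Wood, \emph{One-relator products of left-orderable groups}, arXiv:2611.33084, 2026.

\bibitem[How82]{How}
J.~Howie, \emph{On locally indicable groups}, Math. Z. \textbf{180} (1982), 445--461.

\bibitem[Lev62]{Lev}
F.~Levin, \emph{Solutions of equations over groups}, Bull. Amer. Math. Soc. \textbf{68} (1962), 603--604.

\bibitem[LW17]{LW}
L.~Louder and H.~Wilton, \emph{Stackings and the $W$-cycles conjecture}, Canad. Math. Bull. \textbf{60} (2017), 604--612.

\bibitem[Mag30]{Mag}
W.~Magnus, \emph{\"Uber diskontinuierliche Gruppen mit einer definierenden Relation (Der Freiheitssatz)}, J. Reine Angew. Math. \textbf{163} (1930), 141--165.

\bibitem[Ope26]{OAI}
OpenAI, \emph{Nonsingular systems of equations over arbitrary groups}, preprint, \url{github.com/openai/math}, 2026.

\end{thebibliography}

\end{document}
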